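\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,mathtools,esint}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Div}{div}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\one}{\mathbf 1}
\newcommand{\R}{\mathbb R}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Rc}{\mathcal R}
\allowdisplaybreaks
\title[Polyharmonic rigidity of every order]{Rigidity for polyharmonic equations
of every order under nonnegative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
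\begin{document}
\begin{abstract}
Let $(M^n,g)$ be a complete connected manifold with nonnegative Ricci
curvature, and let $k$ be any positive integer. By means of a truncated
Obata-type inequality, we show that $(-\Delta)^ku=u^p$ has no nonzero
nonnegative solution when $p>1$ is subcritical. At the critical exponent,
such a solution exists only on Euclidean space and is a standard bubble.
Nothing is assumed about growth, energy, volume, or the signs of
the functions $\Delta^ju$.
\end{abstract}
\maketitle

\section{Introduction}

Let $(M^n,g)$ be a complete manifold with nonnegative Ricci curvature, and
consider nonnegative solutions of
\begin{equation}\label{eq:main}
 (-\Delta)^ku=u^p,\qquad p>1 .
\end{equation}
On $\R^n$ with $n>2k$, there is no nonzero solution for
$p<\frac{n+2k}{n-2k}$, and the nonzero solutions for $p=\frac{n+2k}{n-2k}$
are the conformal factors of round metrics. These results are due to
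Gidas--Spruck~\cite{GS} and Caffarelli--Gidas--Spruck~\cite{CGS} for $k=1$,
to Lin~\cite{Lin} for $k=2$, and to Wei--Xu~\cite{WeiXu} in general.
The last three papers use moving planes, which require reflections of the
underlying space.

On curved manifolds the usual substitute is the integral identity of
Obata~\cite{Obata}. In positive Einstein conformal classes, it was extended
to fourth order by V\'etois~\cite{Vetois}, see also Case~\cite{Case}, and
to sixth order by Lin--Wu~\cite{LinWu}. Each order has required a new and
longer identity. On a noncompact manifold there is the further problem of
integrating the identity with no information at infinity.

For $k=1$, the subcritical theorem under $\Ric\ge0$ is already
in~\cite{GS}. The critical case was proved under restrictions on the decay,
the energy, or the dimension by Fogagnolo--Malchiodi--Mazzieri~\cite{FMM},
Catino--Monticelli~\cite{CM}, and Ciraolo--Farina--Polvara~\cite{CFP}.
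These restrictions were removed in the recent preprint~\cite{pLap}.
For $k=2$, Ma--Wu--Wu~\cite{MWW} proved subcritical nonexistence of
superharmonic solutions, and Li--Wu--Zhou~\cite{LWZ} obtained rigidity
theorems at the critical exponent. We have found no corresponding result
for $k\ge3$ in the literature. The following theorem covers every order
and every exponent up to the critical one.

\begin{maintheorem}\label{thm:main}
Let $(M^n,g)$ be a smooth complete connected manifold without boundary,
with $n\ge2$ and $\Ric\ge0$. Let $k\ge1$ be an integer, and let $p>1$ satisfy
$(n-2k)p\le n+2k$. Suppose that $u\in C^{2k}(M)$ is a nonnegative solution
of \eqref{eq:main} and $u\not\equiv0$. Then $n>2k$,
$p=\frac{n+2k}{n-2k}$, the manifold is isometric to $\R^n$, and
\begin{equation}\label{eq:bubble}
 u(x)=\left(\frac{\Gamma(\frac n2+k)}{\Gamma(\frac n2-k)}\right)^{\frac{n-2k}{4k}}
 \left(\frac{2\lambda}{\lambda^2+|x-x_0|^2}\right)^{\frac{n-2k}2}
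\end{equation}
for some $\lambda>0$ and $x_0\in\R^n$.
\end{maintheorem}

On a Ricci-flat manifold, the GJMS operator~\cite{GJMS} of order $2k$ is
$(-\Delta)^k$; see Gover~\cite{Gover}. Theorem~A therefore contains a
noncompact Obata theorem for every order $2k<n$: if a complete Ricci-flat
manifold carries a conformal metric of constant positive $Q$-curvature of
order $2k$, then the manifold is Euclidean and that metric is round.
On $\R^n$ itself, we obtain the classification of Wei--Xu without moving
planes. Some upper bound on $p$ is necessary, since
$\R^m\times\mathbb T^{n-m}$ carries solutions with $p=\frac{m+2k}{m-2k}$
whenever $2k<m<n$.

We do not construct an identity of order $2k$. Instead, we attach to a
solution a chain of $k$ auxiliary conformal factors. The reverse
logarithmic Sobolev inequality of Bakry--Ledoux~\cite{BL} bounds the scalar
curvature of each factor from below in terms of the preceding one.
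These bounds have two consequences for a single first-order functional.
Integrating the top bound shows that the functional is at most a truncation
error. Multiplying the bounds along the chain gives a sharp Hardy
inequality, and this, together with the classical Obata identity, shows
that the functional is coercive. We apply the resulting inequality twice.
An exponential truncation finds a large ball on which $u$ decays like a
bubble. For a quadratic truncation centered there, the error is absorbed
by the coercive side.

Several ingredients have earlier sources. An auxiliary conformal metric
is used for positivity by Lin--Wu~\cite{LinWu}, following
Gursky--Malchiodi~\cite{GM}. The effective dimension and the second-order
identities are of the kind used in~\cite{CFP}. Our functional is built from
the Gagliardo--Nirenberg integrals of del Pino--Dolbeault~\cite{DD}, and
differentiating a Riesz energy along fast diffusion, which lies behind
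Proposition~\ref{prop:upper}, goes back to Carlen--Carrillo--Loss~\cite{CCL}.

In Section~\ref{sec:obata} we formulate the inequality and derive Theorem~A
from it. Section~\ref{sec:prelim} collects heat-kernel and second-order
formulas, and Section~\ref{sec:positivity} constructs the chain.
The inequality is proved in Section~\ref{sec:coercivity}, and the ball of
fast decay is found in Section~\ref{sec:ball}.

\section{The Obata inequality and its consequence}\label{sec:obata}

All operators, distances, and integrals refer to $g$. Integrals are taken
over $M$ unless a domain is shown, and $V(x,r)$ is the volume of $B(x,r)$.
Set
\begin{equation}\label{eq:exponents}
 N=2k\,\frac{p+1}{p-1},\qquad a_l=\frac N2-l,\qquad b_l=\frac N2+l,
 \qquad a=a_k,\qquad b=b_k .
\end{equation}
Then $a>0$ and $p=b/a$. The hypothesis on $p$ says that $N\ge n$, with
equality exactly in the critical case. Positive constants $c,C$ depend only
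on $N$ and $k$ unless we say otherwise. With $P_t=e^{t\Delta}$, let $K_0$ be
the identity and define
\begin{equation}\label{eq:K}
 K_lh=c_l\int_0^\infty t^{l-1}P_th\dd t,\qquad
 c_l=\frac{\Gamma(b_l)}{\Gamma(a_l)\Gamma(l)},\qquad 1\le l\le k .
\end{equation}
These operators are symmetric and preserve positivity.

Multiply $u$ by a constant so that
$(-\Delta)^ku=\frac{\Gamma(b)}{\Gamma(a)}u^p$.
Proposition~\ref{prop:integral} shows that $n>2k$ and that, for a smooth
positive function $w$,
\begin{equation}\label{eq:integral}
 u=w^{-a},\qquad f:=u^p=w^{-b},\qquad u=K_kf .
\end{equation}
The rescaling $(g,w)\mapsto(s^2g,sw)$ preserves \eqref{eq:integral}.
For a positive function $z\in C^2(M)$, define
\begin{gather}
 J_z=\frac2Nz\Delta z-|\nabla z|^2,\qquad
 E_z=z\left(\nabla^2z-\frac{\Delta z}Ng\right),\notag\\
 D_z=|E_z|^2+\frac{N-n}{N^2}(z\Delta z)^2+z^2\Ric(\nabla z,\nabla z).
 \label{eq:JED}
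\end{gather}
The functions $J_z$ and $D_z$ are invariant under rescaling. When $N=n$,
the metric $z^{-2}g$ has scalar curvature $n(n-1)J_z$.

\subsection{The truncated inequality}
A \emph{barrier} is a function $\omega\in C^2(M)$ such that
\[
 \omega\ge C_\omega^{-1}\bigl(1+d(o,\cdot)\bigr)^2,\qquad
 |\nabla\omega|+|\Delta\omega|\le C_\omega\,\omega
\]
for some point $o$ and some $C_\omega>0$. Given a barrier, put
\begin{equation}\label{eq:truncation}
 v=\max\{w,\omega\},\qquad u_\omega=u-v^{-a},\qquad f_\omega=f-v^{-b},
 \qquad z=\bigl(K_1v^{-b_1}\bigr)^{-1/a_1}.
\end{equation}
The functions $u_\omega$ and $f_\omega$ are nonnegative and vanish outside
$\Sigma=\{w<\omega\}$. The truncation error is
\begin{equation}\label{eq:error}
 \Rc(\omega)=\int f_\omega\,K_{k-1}v^{1-b}
 +\int u_\omega\,\omega^{-b-1}
       \bigl(1+|\nabla\omega|^2+\omega|\Delta\omega|\bigr).
\end{equation}

\begin{maintheorem}[Truncated Obata inequality]\label{thm:obata}
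Let $N\ge5$, and let $u$ be as in Theorem~A, normalized by
\eqref{eq:integral}. For every barrier $\omega$, the function $z$ is
positive and of class $C^2$, and
\begin{equation}\label{eq:obata}
 \int z^{-N-1}\left[D_z+(J_z-1)^2+\frac{K_kf_\omega}{u}\right]
 \le C\,\Rc(\omega).
\end{equation}
The constant $C$ depends only on $N$ and $k$.
\end{maintheorem}

\subsection{Deduction of the rigidity theorem}
Besides Theorem~B and Proposition~\ref{prop:integral}, the deduction uses
the lemmas of Section~\ref{sec:prelim} and Proposition~\ref{prop:ball}.

\begin{proof}[Proof of Theorem~A]
Since $N\ge n\ge2k+1$, the inequality $N<5$ forces $k=1$ and $n\in\{3,4\}$.
In these cases the assertion is proved in~\cite{GS} for subcritical $p$
and in~\cite[Theorem~1.1]{CFP} for critical $p$. Assume from now on that
$N\ge5$.

We shall choose $\sigma\in(0,\frac1{4000})$ small, and then
$L\ge\max\{2/\sigma,\sigma^{-b}\}$ large. By Proposition~\ref{prop:ball},
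after rescaling there is a point $o$ such that
\begin{equation}\label{eq:fast}
 w(o)=1,\qquad w\ge10^{-3}\bigl(1+d(o,\cdot)\bigr)^2
 \quad\text{on }B_L=B(o,L).
\end{equation}
Let $\rho$ be the smoothed distance from $o$ in \eqref{eq:rho}, and take
$\omega=\sigma\rho^2$. Then $\Sigma\subset M\setminus B_L$. Put
\[
 G=K_k\one_{B_1},\qquad
 I=\int f_\omega G=\int_{B_1}K_kf_\omega\le\int_{B_1}u<\infty .
\]
By \eqref{eq:fast} and \eqref{eq:gradient}, $u+|\nabla u|\le C$ on $B_1$.
Hence $v=w\le2$ on a ball $B(o,c)$, and \eqref{eq:gaussian} gives $z\le C$
on $B_1$. The left-hand side of \eqref{eq:obata} is therefore at least $cI$.

By \eqref{eq:P3}, the first integral in \eqref{eq:error} is at most
$C\sigma^{1-b}L^{-2}I$. On $\Sigma$ we have $\sigma\rho\ge1$, so the second
is at most $C\sigma\int u_\omega\omega^{-b}$.
Equations \eqref{eq:fast} and \eqref{eq:P2} give
\begin{equation}\label{eq:Kv}
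 K_kv^{-b}\le C(1+\sigma^{-b}L^{-2k})G\le CG .
\end{equation}
Consider a point of $\Sigma$, and recall that $u=K_kf_\omega+K_kv^{-b}$.
If $K_kv^{-b}\le\omega^{-a}$ there, then $u_\omega\le K_kf_\omega$.
Otherwise $\omega^{-a}\le CG$, and the elementary inequality
$f_\omega\ge\omega^{-2k}u_\omega$ gives
$u_\omega\omega^{-b}\le Cf_\omega G$. Using \eqref{eq:Kv} again, we obtain
\[
 \int u_\omega\omega^{-b}\le\int v^{-b}K_kf_\omega+CI\le CI .
\]
Thus $\Rc(\omega)\le C(\sigma+\sigma^{1-b}L^{-2})I$. For small $\sigma$
and large $L$, inequality \eqref{eq:obata} forces $I=0$. Consequently
$v=w$ and $\Rc(\omega)=0$, so $D_z=0$ and $J_z=1$.
By \eqref{eq:Jz}, $z=w$.

Now $w\Delta w=\frac N2(1+|\nabla w|^2)>0$, so \eqref{eq:JED} gives $N=n$
and $E_w=0$. By \eqref{eq:Pfunction}, $(1+|\nabla w|^2)/w$ is a constant
$2/\lambda$, and then $\nabla^2w=g/\lambda$. By Tashiro's
theorem~\cite{Tashiro}, a complete manifold carrying such a function is
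Euclidean. It follows that $w=(\lambda^2+|x-x_0|^2)/(2\lambda)$.
Undoing the normalizations gives \eqref{eq:bubble}.
\end{proof}

\section{Heat-kernel and conformal preliminaries}\label{sec:prelim}

\subsection{The heat kernel}
We use the Bishop--Gromov inequality $V(x,R)\le(R/r)^nV(x,r)$, $R\ge r$,
without comment. The heat kernel $H_t(x,y)$ has total mass one.
With $d=d(x,y)$, it satisfies~\cite{LiYau,Grigoryan}
\begin{gather}
 \frac{c\,e^{-d^2/3t}}{V(x,\sqrt t)}\le H_t(x,y)
 \le\frac{C\,e^{-d^2/5t}}{V(x,\sqrt t)},\label{eq:gaussian}\\
 \sqrt t\,|\nabla_xH_t|+t\,|\partial_tH_t|\le CH_{2t},\qquad
 \Delta_x\log H_t\ge-\frac n{2t}.\label{eq:derivatives}
\end{gather}
If $d\ge r$, $t\le r^2$, and $2r^2\le s\le3r^2$, then \eqref{eq:gaussian}
gives $H_t\le CV(x,r)^{-1}e^{-d^2/5r^2}\le CH_s$.
Averaging in $s$, we obtain for $h\ge0$ and $1\le l\le k$
\begin{equation}\label{eq:short}
 P_th(x)\le\sup_{B(x,r)}h+Cr^{-2l}K_lh(x),\qquad 0<t\le r^2 .
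\end{equation}

Since $\Ric\ge0$ and $N\ge n$, the reverse logarithmic Sobolev inequality of
Bakry--Ledoux~\cite[Theorem~1]{BL} holds with dimension $N$. It states that
$1+\frac{2t}N\Delta\log P_th>0$ and
\begin{equation}\label{eq:BL}
 \frac{P_t(h\log h)}{P_th}-\log P_th\ge
 t\,\frac{\Delta P_th}{P_th}
 -\frac N2\log\left(1+\frac{2t}N\Delta\log P_th\right).
\end{equation}
By approximation and \eqref{eq:derivatives}, it applies to every bounded
positive measurable $h$.

Given $o\in M$, write $B_r=B(o,r)$. Cheeger--Colding~\cite[Theorem~6.33]{CC}
construct cutoffs $0\le\phi_r\le1$, equal to one on $B_r$ and to zero
outside $B_{2r}$, with $r|\nabla\phi_r|+r^2|\Delta\phi_r|\le C$. The function
$\rho=1+\sum_{j\ge0}2^j(1-\phi_{2^j})$ equals one on $B_1$ and satisfies
\begin{equation}\label{eq:rho}
 \frac12\le\frac{\rho}{\max\{1,d(o,\cdot)\}}\le2,\qquad
 |\nabla\rho|+\rho\,|\Delta\rho|\le C .
\end{equation}

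\subsection{Potentials}
\begin{lemma}\label{lem:regularity}
Let $1\le l\le k$, let $h\ge0$ be locally Lipschitz, and suppose that
$F=K_lh$ is finite. Then $F\in W^{3,q}_{\rm loc}$ for all $q<\infty$,
$-\Delta F=a_l(b_l-1)K_{l-1}h$, and
\begin{equation}\label{eq:gradient}
 r|\nabla F(x)|\le C\Bigl(F(x)+r^{2l}\sup_{B(x,r)}h\Bigr)
 \qquad\text{for all }x\in M,\ r>0.
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{eq:gaussian} and \eqref{eq:short}, the functions $K_jh$, $j\le l$,
are locally bounded. The equation holds in distributions for compactly
supported $h$, by integration by parts in $t$, and in general by monotone
convergence. Elliptic regularity and induction on $l$ give the first
assertion. By \eqref{eq:derivatives},
$|\nabla F|\le C\int_0^\infty t^{l-3/2}P_th\dd t$. The range $t\ge r^2$
contributes at most $CF/r$, and \eqref{eq:short} controls the rest.
\end{proof}

\begin{lemma}\label{lem:potentials}
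For $1\le l\le k$ and $L\ge1$,
\begin{gather}
 K_l\one_{B_1}\ge c\rho^{-2a_l},\label{eq:P1}\\
 K_l\bigl(\rho^{-2b_l}\one_{M\setminus B_L}\bigr)\le CL^{-2l}K_l\one_{B_1},
 \qquad K_l\rho^{-2b_l}\le CK_l\one_{B_1},\label{eq:P2}\\
 K_{k-1}\rho^{2-2b}\le C\rho^{-2}K_k\one_{B_1}
 \quad\text{on }M\setminus B_2.\label{eq:P3}
\end{gather}
\end{lemma}
\begin{proof}
For $R\ge1$, \eqref{eq:gaussian} gives $\one_{B_R}\le CR^NP_{R^2}\one_{B_1}$.
Integration over $R\ge3\rho(x)$ proves \eqref{eq:P1}.
Since $K_lP_th\le K_lh$ for $h\ge0$, we also have
$K_l\one_{B_R}\le CR^NK_l\one_{B_1}$. Summation over dyadic annuli proves
\eqref{eq:P2}, because $N-2b_l=-2l$.
For $k=1$, \eqref{eq:P3} is \eqref{eq:P1}. For $k\ge2$, its left-hand side
is at most $CK_{k-1}\one_{B_1}$ by \eqref{eq:P2}. Split the latter integral
at $t=r^2$, where $r=d(o,x)-1$, and use \eqref{eq:short} with $l=k$.
\end{proof}

\subsection{Second-order identities}
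\begin{lemma}\label{lem:identities}
Let $z\in C^2\cap W^{3,2}_{\rm loc}$ be positive. Drop the subscript
in \eqref{eq:JED}, and put $Y=|\nabla z|^2$ and $j=J-1$. Then
\begin{gather}
 -\Delta z^{-\beta}=\beta z^{-\beta-2}
   \left[\frac N2J+\left(\frac N2-1-\beta\right)Y\right],
   \qquad\beta\in\R,\label{eq:power}\\
 \nabla\frac{1+Y}z=z^{-2}\bigl(2E(\nabla z)+j\nabla z\bigr),
   \label{eq:Pfunction}\\
 \Div(z^{-N}\nabla z)=\frac N2z^{-N-1}(J-Y),\label{eq:div1}\\
 \Div\left[z^{-N}\left(E(\nabla z)-\frac{N-1}2j\nabla z\right)\right]
 =z^{-N-1}\left[D-\frac{N(N-1)}4j(J-Y)\right].\label{eq:div2}
\end{gather}
\end{lemma}
\begin{proof}
The first three formulas follow from $z\Delta z=\frac N2(J+Y)$ and
$2z\nabla^2z=2E+(J+Y)g$. Next,
\[
 D=z^2\left[|\nabla^2z|^2-\frac{(\Delta z)^2}N+\Ric(\nabla z,\nabla z)\right],
 \qquad z\nabla J=\frac2Nz^2\nabla\Delta z-2E(\nabla z).
\]
Bochner's formula therefore gives
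\[
 \Div\bigl(z^{-N}E(\nabla z)\bigr)
 =z^{-N-1}D+\frac{N-1}2z^{-N}\ip{\nabla J}{\nabla z}.
\]
Combining this with \eqref{eq:div1} proves \eqref{eq:div2}.
\end{proof}

\section{Positivity derived from the polyharmonic equation}
\label{sec:positivity}

\subsection{The integral equation}
The cutoffs of Section~\ref{sec:prelim} give no control of $\Delta^k$.
We use the wave equation to obtain test functions that do.

\begin{proposition}\label{prop:integral}
Let $u$ be as in Theorem~A, multiplied by a constant so that
$(-\Delta)^ku=\frac{\Gamma(b)}{\Gamma(a)}f$ with $f=u^p$.
Then $M$ is noncompact, $n>2k$, $u$ is smooth and positive, and $u=K_kf$.
On every ball,
\begin{equation}\label{eq:averages}
 \fint_{B(x,r)}\bigl(u+r|\nabla u|+r^2|\Delta u|+r^{2k}f\bigr)\le Cr^{-a}.
\end{equation}
\end{proposition}
\begin{proof}
Writing $(1-s^2\Delta)^{-n}$ as an integral of $P_t$ and using
\eqref{eq:gaussian}, we get
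\begin{equation}\label{eq:resolvent}
 |h(x)|\le CV(x,s)^{-1/2}\,\|(1-s^2\Delta)^nh\|_{L^2}.
\end{equation}
Fix an even Schwartz function $\phi$ with $\phi(0)=1$ whose Fourier
transform is supported in $[-1,1]$, and let $\Phi_s=\phi(s\sqrt{-\Delta})$.
By finite propagation speed~\cite{CGT}, the kernels of $\Phi_s$ and
$s^{2k}\Delta^k\Phi_s$ vanish for $d(x,y)>s$, and $\Phi_s1=1$.
By \eqref{eq:resolvent}, its dual, and the spectral theorem, both kernels
are bounded by $C/V(x,s)$.

Let $\eta\in C_c^\infty(B(x,3r/2))$ equal one on $B(x,r)$, with
$0\le\eta\le1$ and $|\nabla\eta|\le3/r$. For $0<\varepsilon<\frac14$, the
function $\zeta=\Phi_{\varepsilon r}\eta\in C_c^\infty(B(x,2r))$ satisfies
$|\zeta-\eta|\le C\varepsilon$ and $|\Delta^k\zeta|\le C(\varepsilon r)^{-2k}$.
Test the equation with $\zeta$ and apply Young's inequality to $u=f^{1/p}$.
For $A(x,r)=r^b\fint_{B(x,r)}f$, this gives
\[
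 A(x,r)\le C\varepsilon A(x,2r)+C_\varepsilon .
\]
We absorb the first term as in~\cite{Simon}. Fix $o$ and $R$, and let
$A^*<\infty$ be the supremum of $A(x,r)$ subject to $d(o,x)+4r\le R$.
For such $x$ and $r$, the ball $B(x,2r)$ is covered by at most $C$ balls
$B(y,r/2)$ with $y\in B(x,2r)$, and these obey the same constraint. Hence
$A^*\le C\varepsilon A^*+C_\varepsilon$. Taking $\varepsilon$ small and
letting $R\to\infty$, we find $A\le C$. By \eqref{eq:gaussian} and Jensen's
inequality,
\begin{equation}\label{eq:heat-decay}
 P_tf\le Ct^{-b/2},\qquad P_tu\le Ct^{-a/2}.
\end{equation}

For $\psi\in C_c^\infty(M)$, the function $\psi_s=\cos(s\sqrt{-\Delta})\psi$
is smooth and supported within distance $|s|$ of the support of $\psi$.
By \eqref{eq:resolvent}, $\psi_s$ and $\Delta^k\psi_s$ are bounded by
$C_\psi(1+|s|)^{n/2}$. We may therefore test the equation with $\psi_s$
and integrate against $(4\pi t)^{-1/2}e^{-s^2/4t}\dd s$. The result is
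$(-\partial_t)^kP_tu=\frac{\Gamma(b)}{\Gamma(a)}P_tf$. Thus
\[
 P_tu-c_k\int_t^\infty(s-t)^{k-1}P_sf\dd s
\]
is a polynomial in $t$. It tends to zero as $t\to\infty$ by
\eqref{eq:heat-decay}, so it vanishes. Letting $t\to0$ gives $u=K_kf>0$,
and $u$ is smooth by elliptic regularity. Finiteness of $K_kf$ and the lower
bound in \eqref{eq:gaussian} force $M$ to have infinite volume and $n>2k$.

Finally, $|\nabla u|\le C\int_0^\infty t^{k-3/2}P_tf\dd t$ and
$|\Delta u|\le CK_{k-1}f$. Since $\fint_{B(x,r)}h\le CP_{r^2}h(x)$ for
$h\ge0$, \eqref{eq:heat-decay} implies \eqref{eq:averages}.
\end{proof}

\subsection{The chain of conformal factors}
On $\R^n$ with $N=n$, the function $q_t$ in the next lemma is $|e+y-x|^2$.
It replaces the squared distance on a curved manifold.

\begin{lemma}\label{lem:moment}
Fix $x\in M$ and $e\in T_xM$, and set
\[
 q_t(y)=|e+2t\nabla_x\log H_t(x,y)|^2+4t^2\Delta_x\log H_t(x,y)+2Nt .
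\]
Then $q_t\ge0$, and for all $s,t>0$,
\begin{equation}\label{eq:moment}
 P_t(e^{-sq_t})(x)\le(1+4st)^{-N/2}\exp\left(-\frac{s|e|^2}{1+4st}\right).
\end{equation}
\end{lemma}
\begin{proof}
Nonnegativity follows from \eqref{eq:derivatives}. Expanding the square
gives, at $x$,
\begin{equation}\label{eq:q-linear}
 P_t(q_th)=(|e|^2+2Nt)P_th+4t\ip e{\nabla P_th}+4t^2\Delta P_th .
\end{equation}
Take $h=e^{-sq_t}$, and put $X=2t\nabla\log P_th(x)$ and
$\beta=1+\frac{2t}N\Delta\log P_th(x)>0$. The right-hand side of
\eqref{eq:q-linear} equals $(|e+X|^2+2Nt\beta)P_th$, so \eqref{eq:BL} reads
\[
 -\log P_th(x)\ge s|e+X|^2+\frac{|X|^2}{4t}
   +\frac N2\bigl[(1+4st)\beta-1-\log\beta\bigr].
\]
Minimizing over $X$ and $\beta$ proves \eqref{eq:moment}.
\end{proof}

For a positive locally Lipschitz function $v$, define
\[
 v_0=v,\qquad v_l=\bigl(K_lv^{-b_l}\bigr)^{-1/a_l},\qquad
 \theta_l=\frac{2a_{l-1}b_l}N=2+\frac{2a_lb_{l-1}}N>2
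 \qquad(1\le l\le k).
\]
For $\tau>0$ and $\xi\in T_xM$, define at the point $x$
\begin{equation}\label{eq:L}
 \Lc^l_{\tau,\xi}F=\frac1{a_l(b_l-1)}\left[-\tau\Delta F
 +(l-1)\left(a_l\frac{1+|\xi|^2}\tau F+2\ip\xi{\nabla F}\right)\right].
\end{equation}

\begin{proposition}\label{prop:chain}
Let $v\ge w$ be locally Lipschitz. For $1\le l\le k$, the function
$F=K_lv^{-b_l}$ is finite, $\Lc^l_{\tau,\xi}F>0$, and
\begin{equation}\label{eq:holder}
 K_{l-1}v^{1-b_l}\le
 \bigl(\Lc^l_{\tau,\xi}F\bigr)^{1-1/b_l}\,\tau^{-(a_l+1)/b_l}
\end{equation}
for all $x,\tau,\xi$. Consequently,
\begin{equation}\label{eq:chain}
 J_{v_l}\ge\left(\frac{v_l}{v_{l-1}}\right)^{\theta_l}.
\end{equation}
\end{proposition}
\begin{proof}
We have $K_kv^{-b}\le u$, and \eqref{eq:holder} passes finiteness from level
$l$ to level $l-1$. We may thus assume that $F$ is finite. In this proof
only, write $a=a_l$ and $b=b_l$. For $l=1$ we have
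$\Lc^1_{\tau,\xi}F=\tau v^{-b}$, and \eqref{eq:holder} is an equality.

Let $l\ge2$. Put $\lambda=2\tau/(1+|\xi|^2)$ and $e=\lambda\xi$, so that
$\tau=(\lambda^2+|e|^2)/(2\lambda)$. On $M\times(0,\infty)$ consider
\[
 Q(y,t)=\frac{\lambda^2+q_t(y)}{2\lambda}>0,\qquad
 \mathrm d\nu=c_{l-1}t^{l-2}H_t(x,y)\dd y\dd t .
\]
Integrate \eqref{eq:q-linear} with $h=v^{-b}$ against $c_{l-1}t^{l-2}\dd t$.
All terms converge absolutely by \eqref{eq:derivatives} and \eqref{eq:short}.
We use
\[
 \frac{c_{l-1}}{c_l}=\frac{l-1}{a(b-1)},\qquad
 K_{l-1}h=\frac{-\Delta F}{a(b-1)},\qquad
 c_l\int_0^\infty t^l\Delta P_th\dd t=-lF .
\]
Since $2N-4l=4a$, this gives
\begin{equation}\label{eq:first-moment}
 \int Qv^{-b}\dd\nu=\Lc^l_{\tau,\xi}F(x).
\end{equation}
Next, write $\Gamma(b-1)X^{1-b}=\int_0^\infty s^{b-2}e^{-sX}\dd s$ with
$X=\lambda^2+q_t$. Apply \eqref{eq:moment}, and replace $t$ by the variable
$\sigma=s/(1+4st)$. We find
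\begin{align*}
 \int(\lambda^2+q_t)^{1-b}\dd\nu
 &\le\frac{4^{1-l}c_{l-1}}{\Gamma(b-1)}
   \iint_{0<\sigma<s}(s-\sigma)^{l-2}\sigma^ae^{-s\lambda^2-\sigma|e|^2}
   \dd s\dd\sigma\\
 &=(2\lambda)^{2-2l}(\lambda^2+|e|^2)^{-a-1}.
\end{align*}
Equivalently, $\int Q^{1-b}\dd\nu\le\tau^{-a-1}$. Since
$v^{1-b}=(Qv^{-b})^{1-1/b}(Q^{1-b})^{1/b}$, H\"older's inequality and
\eqref{eq:first-moment} prove \eqref{eq:holder}.

Finally, for any $l$, take $\tau=sv_l$ and $\xi=s\nabla v_l$ with $s>0$.
By \eqref{eq:power},
\[
 \Lc^l_{\tau,\xi}F=\frac{v_l^{-a-1}}{b-1}
       \left(\frac N2sJ_{v_l}+\frac{l-1}s\right).
\]
The left-hand side of \eqref{eq:holder} is $v_{l-1}^{-a-1}>0$, so letting
$s\to\infty$ shows that $J_{v_l}>0$. The choice $s=J_{v_l}^{-1/2}$ gives
$(v_l/v_{l-1})^{a+1}\le J_{v_l}^{N/(2b)}$, which is \eqref{eq:chain}.
\end{proof}

The function $z$ in \eqref{eq:truncation} is $v_1$. It is therefore
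positive and has the regularity required in Lemma~\ref{lem:identities}.
By Lemma~\ref{lem:regularity} and \eqref{eq:power},
\begin{equation}\label{eq:Jz}
 J_z=(z/v)^{\frac{N+2}2}.
\end{equation}

\subsection{The Hardy inequality}
Call $W\ge0$ a \emph{Hardy weight} if
\[
 \frac{N(N-2)}4\int W\zeta^2\le\int|\nabla\zeta|^2
\]
for all compactly supported Lipschitz $\zeta$. By H\"older's inequality,
a weighted geometric mean of Hardy weights is a Hardy weight.
For any positive $z\in C^2$, \eqref{eq:power} with $\beta=a_1$ gives
\begin{equation}\label{eq:ground}
 \int|\nabla\zeta|^2=\frac{N(N-2)}4\int J_zz^{-2}\zeta^2
   +\int z^{2-N}|\nabla(z^{a_1}\zeta)|^2 .
\end{equation}
Thus $J_zz^{-2}$ is a Hardy weight whenever $J_z\ge0$.

\begin{proposition}\label{prop:hardy}
Let $v$ and $z$ be given by \eqref{eq:truncation}. There is a function $Z$
such that $Zz^{-2}$ is a Hardy weight and
\begin{equation}\label{eq:Z}
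 Z\ge1+c\,\frac{K_kf_\omega}u .
\end{equation}
\end{proposition}
\begin{proof}
By \eqref{eq:chain}, $W_l[v]=v_l^{\theta_l-2}v_{l-1}^{-\theta_l}$ is a Hardy
weight for $1\le l\le k$. The same holds with $w$ in place of $v$, and then
$w_k=w_0=w$ by \eqref{eq:integral}. Choose $\alpha_l>0$ with
$\sum\alpha_l=1$ and $\alpha_{l+1}\theta_{l+1}=\alpha_l(\theta_l-2)$.
All intermediate factors cancel in $\prod W_l[w]^{\alpha_l}$. The exponents
add up to $-2$, so the product is $w^{-2}$. Hence
$w^{-2}=v_k^{-2}(v_k/w)^2$ is a Hardy weight.

If $v_l^{-2}X$ is a Hardy weight, then so is
\[
 W_l[v]^{2/\theta_l}\bigl(v_l^{-2}X\bigr)^{1-2/\theta_l}
 =v_{l-1}^{-2}X^{1-2/\theta_l}.
\]
Applying this for $l=k,\dots,2$ shows that $Zz^{-2}$ is a Hardy weight,
where $Z=(v_k/w)^\kappa$ and $\kappa=2\prod_{l=2}^k(1-2/\theta_l)>0$.
Finally, $(w/v_k)^a=1-K_kf_\omega/u$, so
$Z-1\ge\log Z\ge\frac\kappa aK_kf_\omega/u$.
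\end{proof}

\section{Coercivity and proof of the Obata inequality}\label{sec:coercivity}

Fix a barrier and use the notation \eqref{eq:truncation}. We estimate
$\Fc-\Ec$ from both sides, where
\[
 \Fc=\int v^{-N-1}|\nabla v|^2,\qquad \Ec=\int v^{-N-1}<\infty .
\]
Let $\eta_R$ be a Lipschitz cutoff equal to one on $B_R$ and to zero outside
$B_{2R}$, with $|\nabla\eta_R|\le1/R$.

\subsection{The upper bound}
\begin{proposition}\label{prop:upper}
The integral $\Fc$ is finite, and $\Fc-\Ec\le C\Rc(\omega)$.
\end{proposition}
\begin{proof}
By \eqref{eq:averages} and $b>2$, the function
$\omega^{1-b}(u+|\nabla u|+|\Delta u|)$ is integrable. Set
\[
 X=\frac1{a(b-1)}\int v^{1-b}(-\Delta u)=\int f\,K_{k-1}v^{1-b}.
\]
Almost everywhere,
\[
 \ip{\nabla v^{1-b}}{\nabla u}
 =a(b-1)v^{-N-1}|\nabla v|^2+\ip{\nabla\omega^{1-b}}{\nabla u_\omega}.
\]
The first term on the right is nonnegative and the second is integrable.
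Integrating by parts against $\eta_R$ and letting $R\to\infty$, we obtain
$\Fc<\infty$ and
\begin{equation}\label{eq:X}
 X=-\frac1a\int v^{-b}\ip{\nabla v}{\nabla u}=\Fc+R_0,\qquad
 R_0=-\frac1{a(b-1)}\int u_\omega\,\Delta\omega^{1-b}.
\end{equation}

Apply \eqref{eq:holder} to the function $w$, with $l=k$, $\tau=v(x)$, and
$\xi=\nabla v(x)$. By $v\ge w$ and Young's inequality,
\[
 b\,K_{k-1}v^{1-b}\le b\,K_{k-1}w^{1-b}
 \le(b-1)\Lc^k_{v,\nabla v}u+v^{-a-1}
\]
almost everywhere. Multiply by $v^{-b}=f-f_\omega$ and integrate.
By \eqref{eq:L} and \eqref{eq:X},
\[
 bX-b\int f_\omega K_{k-1}v^{1-b}
 \le(b-1)X+(k-1)(\Ec+\Fc+R_1-2X)+\Ec,
\]
where $R_1=\int u_\omega\omega^{-b-1}(1+|\nabla\omega|^2)$.
Substituting $X=\Fc+R_0$ gives
\[
 k(\Fc-\Ec)\le b\int f_\omega K_{k-1}v^{1-b}+(k-1)R_1-(2k-1)R_0
 \le C\Rc(\omega).\qedhere
\]
\end{proof}

\subsection{The lower bound}
We use the notation of Lemma~\ref{lem:identities} for $z$, and write
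$\mathrm d\mu=z^{-N-1}\dd v_g$.

\begin{proposition}\label{prop:lower}
If $N\ge5$, then $\Fc-\Ec\ge c\int(D+j^2+Z-1)\dd\mu$.
\end{proposition}
\begin{proof}
\textit{Behavior at infinity.} In this step only, constants may depend on
$u$ and $\omega$. By \eqref{eq:P1}, $z\le C\rho^2\le Cv$. Hence $z/v$ is
bounded, and so is $J$ by \eqref{eq:Jz}. Apply \eqref{eq:gradient} to
$z^{-a_1}=K_1v^{-b_1}$ with $r=\rho(x)/8$. Since $v^{-b_1}\le C\rho^{-N-2}$,
we get $|\nabla z|\le Cz/\rho$. Thus $z$ is comparable to $z(x)$ on $B(x,r)$.
Testing the Hardy weight $z^{-2}$ with a cutoff on this ball gives
$z\ge c\rho$. Therefore $1+Y\le Cz^2/\rho^2$, and
\begin{equation}\label{eq:cutoff}
 \int(1+Y)\dd\mu\le C\int\rho^{-N-1}<\infty,\qquad
 \int z^2(1+Y)|\nabla\eta_R|^2\dd\mu\le\frac CR .
\end{equation}
These bounds and Cauchy--Schwarz remove all cutoff terms below.
Test \eqref{eq:div1} and \eqref{eq:div2} with $\eta_R^2$. Since $|E|^2\le D$,
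the second identity first gives $\int D\dd\mu<\infty$. In the limit,
\begin{equation}\label{eq:integrated}
 \int Y\dd\mu=\int J\dd\mu,\qquad
 \int jY\dd\mu=\int jJ\dd\mu-\frac4{N(N-1)}\int D\dd\mu .
\end{equation}

\smallskip\noindent\textit{The Hardy term.}
Use Proposition~\ref{prop:hardy} and \eqref{eq:ground} with
$z^{a_1}\zeta=\eta_R\sqrt{(1+Y)/z}$. By \eqref{eq:Pfunction},
\[
 \left|\nabla\sqrt{\frac{1+Y}z}\right|^2\le\frac{(2\sqrt D+|j|)^2}{4z^3}.
\]
Letting $R\to\infty$ gives
\[
 \int(1+Y)(Z-J)\dd\mu\le\frac1{N(N-2)}\int(2\sqrt D+|j|)^2\dd\mu .
\]
Since $Z-J=(Z-1)-j$ and $Z\ge1$, \eqref{eq:integrated} yields
\begin{equation}\label{eq:hardy-term}
 \int(2j+j^2)\dd\mu\ge\int\left[Z-1+\frac{4D}{N(N-1)}
   -\frac{(2\sqrt D+|j|)^2}{N(N-2)}\right]\dd\mu .
\end{equation}

\smallskip\noindent\textit{Comparison of $v$ and $z$.}
Put
\[
 \delta=\frac1{N-1}\le\frac14,\qquad \alpha=\frac1{1+3\delta},\qquad
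 \psi=z^{-\frac{N-1}2},\qquad 1+s=(z/v)^{\frac{N-1}2}.
\]
Then $J=(1+s)^{1+3\delta}$ by \eqref{eq:Jz}, and
\[
 \Ec=\int J(1+s)^{1+\delta}\dd\mu,\qquad
 \Fc=4\delta^2\int\Bigl[\ip{\nabla\psi}{\nabla((1+2s)\psi)}
       +|\nabla(s\psi)|^2\Bigr].
\]
By \eqref{eq:power}, $-4\delta^2\psi\Delta\psi=\delta z^{-N-1}(NJ-Y)$.
Integrate the first term of $\Fc$ by parts, and apply the Hardy weight
$Jz^{-2}$ to the second. As $\delta^2N(N-2)=1-\delta^2$, we obtain
\begin{equation}\label{eq:F-lower}
 \Fc\ge\int\bigl[\delta(1+2s)(NJ-Y)+(1-\delta^2)Js^2\bigr]\dd\mu .
\end{equation}
For $0\le\beta\le1$ and $s>-1$, Bernoulli's inequalities give
\[
 1+(1+\beta)s\le(1+s)^{1+\beta}\le(1+s)(1+\beta s).
\]
With $\beta=3\delta$, this says
$\alpha j-3\delta\alpha s^2\le s\le\alpha j$.
Use $-sY\ge-\alpha jY$ in \eqref{eq:F-lower}, and eliminate $Y$ by
\eqref{eq:integrated}. Since $\delta\alpha=\frac1{N+2}$,
\[
 \Fc-\Ec\ge\int J\Psi\dd\mu+\frac8{N(N-1)(N+2)}\int D\dd\mu,
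\]
where
\begin{align*}
 \Psi&=1+2(1+\delta)s-2\delta\alpha j+(1-\delta^2)s^2-(1+s)^{1+\delta}\\
 &\ge(1+\delta)s-2\delta\alpha j+(1-\delta-\delta^2)s^2\\
 &\ge(1-\delta)\alpha j
     +\bigl[1-\delta-\delta^2-3\delta\alpha(1+\delta)\bigr]s^2 .
\end{align*}
The bracket decreases in $\delta$ and equals $\frac{17}{112}$ at
$\delta=\frac14$. Also $(1-\delta)\alpha=\frac{N-2}{N+2}$. Hence
\begin{equation}\label{eq:comparison}
 \Fc-\Ec\ge\frac{N-2}{N+2}\int(j+j^2)\dd\mu
   +\frac8{N(N-1)(N+2)}\int D\dd\mu .
\end{equation}

\smallskip\noindent\textit{Collection of terms.}
Write $j+j^2=\frac12(2j+j^2)+\frac12j^2$ in \eqref{eq:comparison}, insert
\eqref{eq:hardy-term}, and use
$(2\sqrt D+|j|)^2\le\frac{4(N+2)}ND+\frac{N+2}2j^2$. The result is
\[
 \Fc-\Ec\ge\int\left[\frac{2D}{N^2(N-1)}
  +\left(\frac{N-2}{2(N+2)}-\frac1{4N}\right)j^2
  +\frac{N-2}{2(N+2)}(Z-1)\right]\dd\mu .
\]
All three coefficients are positive for $N\ge5$.
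\end{proof}

\begin{proof}[Completion of the proof of Theorem~B]
Combine Propositions~\ref{prop:upper} and~\ref{prop:lower} with
\eqref{eq:Z}.
\end{proof}

\section{Construction of a ball of fast decay}\label{sec:ball}

\begin{proposition}\label{prop:ball}
Under the hypotheses of Theorem~B, for every $L>0$ there are a point $o$
and a rescaling $(g,w)\mapsto(s^2g,sw)$ for which \eqref{eq:fast} holds.
\end{proposition}

\subsection{The exponential barrier}
Let $S$ be large and put $\lambda=e^{-S}$. Limits and the notation
$o(\cdot)$ refer to $S\to\infty$. There is a point $x_*$ with
$w\ge w(x_*)/2$ on $B(x_*,\lambda^{-2}w(x_*))$. Otherwise, as in the
doubling lemma of~\cite{PQS}, we could construct a Cauchy sequence along
which $w\to0$. After rescaling,
\begin{equation}\label{eq:picked}
 w(x_*)=\lambda,\qquad w\ge\frac\lambda2\quad\text{on }B(x_*,1/\lambda).
\end{equation}
Let $\rho$ be centered at $x_*$. Both sides of \eqref{eq:obata} are linear
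in the measure, so we may divide all integrals and volumes by $V(x_*,1)$.

Put $m(r)=\int_{\{\rho\le r\}}w^{-N-1}$. By \eqref{eq:gradient} with radius
$\lambda$, we have $w\le2\lambda$ on $B(x_*,c\lambda)$, and so
$m(1)\ge ce^S$. By \eqref{eq:picked}, $m(2S^4)\le e^{CS}$. Comparing
consecutive radii $1+iS^2$, we find $r\in[1,2S^4]$ such that
\begin{equation}\label{eq:pigeonhole}
 m(r+S^2)\le e^{C/S}m,\qquad m:=m(r)\ge ce^S .
\end{equation}
Take the barrier $\omega=\lambda^2e^{\rho-r}$. It satisfies
$|\nabla\omega|+|\Delta\omega|\le C\omega$, and \eqref{eq:picked} gives
$\Sigma\subset\{\rho>r+1\}$.

\begin{lemma}\label{lem:small-error}
For this barrier, $\Rc(\omega)=o(m)$.
\end{lemma}
\begin{proof}
On $\{\rho>r+S^2\}$, the barrier is at least $e^{S^2-2S}$ and grows
exponentially. By \eqref{eq:averages}, the integral of
$f\omega^{-a-1}+u\omega^{1-b}$ over this set tends to zero. Everywhere,
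\[
 uv^{-b-1}\le fv^{-a-1}\le w^{-N-1}.
\]
Hence \eqref{eq:pigeonhole} gives
\begin{equation}\label{eq:I1}
 I_1:=\int_\Sigma f\omega^{-a-1}=o(m),\qquad \int uv^{-b-1}\le2m .
\end{equation}
Splitting according to whether $v\le1/S$, we also get
\[
 I_2:=\int uv^{1-b}\le2S^{-2}m+CS^{b-1+4N}=o(m).
\]
The second integral in \eqref{eq:error} is at most $I_1+CI_2$.
If $k=1$, the first is at most $I_1$.

For $k\ge2$, the first integral is at most
\[
 c_{k-1}\int_0^\infty\int_\Sigma\int_M
      t^{k-2}H_t(x,y)\,v(x)^{1-b}f(y)\dd x\dd y\dd t .
\]
Fix $\Lambda\ge1$. Since $\int_\tau^\infty t^{k-2}P_tf\dd t\le Cu/\tau$,
the region $t\ge\min\{1,\Lambda v(x)^2\}$ contributes at most
$CI_2+Cm/\Lambda$, by \eqref{eq:I1}. In the remaining region, $t<1$ and
$v(x)\ge\max\{\omega(x),\sqrt{t/\Lambda}\}$. As $\log\omega$ is
$C$-Lipschitz, \eqref{eq:gaussian} gives $P_t\omega^{1-b}\le C\omega^{1-b}$
for $t\le1$. This region therefore contributes at most
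\[
 C\int_\Sigma f\int_0^\infty t^{k-2}
     \max\bigl\{\omega,\sqrt{t/\Lambda}\bigr\}^{1-b}\dd t
 \le C\Lambda^{k-1}I_1 .
\]
Here the inner integral converges because $2k-1-b=-a-1<0$.
Let $S\to\infty$ and then $\Lambda\to\infty$.
\end{proof}

\subsection{Selection of the ball}
\begin{proof}[Proof of Proposition~\ref{prop:ball}]
Fix $R=4L+8$, and keep the barrier just constructed.

\smallskip\noindent\textit{A covering.}
Set $M_1=M$. As long as $M_i$ is nonempty, let $y_i$ minimize $v$ on $M_i$,
and put
\[
 \lambda_i=v(y_i),\qquad M_{i+1}=\{x\in M_i:d(x,y_i)\ge2Rv(x)\}.
\]
The set $M_2$ is compact and the points $y_i$ are uniformly separated,
so the process stops. For $i'<i$ we have $\lambda_{i'}\le\lambda_i$ and
$d(y_i,y_{i'})\ge2R\lambda_i$. Hence the balls
$\mathcal B_i=B(y_i,R\lambda_i)$ are disjoint. Moreover, $v\ge\lambda_i/2$
on $\mathcal B_i$. This is clear at points of $M_i$, and any other
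$x\in\mathcal B_i$ satisfies $2Rv(x)>d(x,y_{i'})\ge R\lambda_i$ for some
$i'<i$. On $M_i\setminus M_{i+1}$ we have
$v\ge\max\{\lambda_i,d(\cdot,y_i)/(2R)\}$, and so
\begin{equation}\label{eq:cell}
 \int_{M_i\setminus M_{i+1}}v^{-N-1}\le C\lambda_i^{-N-1}V(y_i,R\lambda_i).
\end{equation}

Let $\Omega=\{\rho\le r,\ w\le1/S\}$. On this set $v=w$, and
$\int_\Omega v^{-N-1}\ge m-CS^{5N+1}\ge m/2$. Keep only the indices for
which $M_i\setminus M_{i+1}$ meets $\Omega$. The corresponding balls lie
within distance $3R/S$ of $\Omega$, so they miss $\Sigma$ for large $S$.
By \eqref{eq:cell}, $\sum\lambda_i^{-N-1}V(y_i,R\lambda_i)\ge cm$, with the
sum over the kept indices. Theorem~B and Lemma~\ref{lem:small-error} now
provide a kept index such that
\[
 \lambda_i^{N+1}\fint_{\mathcal B_i}z^{-N-1}\bigl[D_z+(J_z-1)^2\bigr]=o(1).
\]
Put $o=y_i$ and rescale so that $\lambda_i=1$. Then
\begin{equation}\label{eq:selected}
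 w(o)=1,\qquad v=w\ge\frac12\ \text{ on }B_R,\qquad
 \fint_{B_R}z^{-N-1}\bigl[D_z+(J_z-1)^2\bigr]\to0 .
\end{equation}

\smallskip\noindent\textit{Local estimates.}
By \eqref{eq:gradient}, $|\nabla u|\le C$ on $B_{R-1}$, so $w\le2$ on a
ball $B_c$. By \eqref{eq:gaussian}, the potentials $u$ and $z^{-a_1}$ are
then at least $c_R>0$ on $B_R$. In particular $z\le C_R$, and another use of
\eqref{eq:gradient} gives
\[
 |\nabla\log w|+|\nabla\log z|\le C_R\quad\text{on }B_{R-1}.
\]
Together with \eqref{eq:Jz}, \eqref{eq:selected}, and volume comparison,
this implies
\[
 \fint_{B_R}D_z\to0,\qquad
 J_z\to1\ \text{ and }\ \frac zw\to1\quad\text{uniformly on }B_{R-2}.
\]

\smallskip\noindent\textit{Convexity along geodesics.}
Suppose that \eqref{eq:fast} fails at points $x_S\in B_L$ along a sequence
$S\to\infty$. We may assume that $d(o,x_S)\to\ell$.
The segment inequality~\cite[Theorem~2.11]{CC} states that
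\[
 \int_{A_1\times A_2}\int_{\gamma_{xy}}h
 \le C\varrho\,\bigl(\operatorname{Vol}A_1+\operatorname{Vol}A_2\bigr)
       \int_{B_{2\varrho}}h
\]
for $h\ge0$ and $A_1,A_2\subset B_\varrho$, where $\gamma_{xy}$ is a minimal
geodesic from $x$ to $y$. Apply it with $h=D_z$ and $\varrho=L+1$ to balls
about $o$ and $x_S$ whose radii tend to zero sufficiently slowly.
We obtain unit-speed minimal geodesics $\gamma\subset B_{R-2}$ whose
endpoints are at distance $o(1)$ from $o$ and $x_S$, with
$\int_\gamma D_z\to0$. The function $\phi=\sqrt{z\circ\gamma}$ satisfies
\[
 4\phi^3\phi''=J_z+|\nabla z|^2-\ip{\nabla z}{\dot\gamma}^2
     +2E_z(\dot\gamma,\dot\gamma)\ge J_z-2\sqrt{D_z}.
\]
These functions are uniformly Lipschitz. A subsequence converges to a
function $\phi$ on $[0,\ell]$ with
\[
 \phi(0)=1,\qquad \phi^2\ge\frac12,\qquad
 \phi(\ell)^2\le10^{-3}(1+\ell)^2,
\]
and $\phi''\ge\frac14\phi^{-3}$ in distributions. The last two displayed
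bounds force $\ell>20$. If $\phi(20)\le2$, convexity gives $\phi\le2$ and
hence $\phi''\ge\frac1{32}$ on $[0,20]$. Then
$\phi(10)\le\frac32-\frac{100}{64}<0$, which is impossible.
So $\phi(20)>2$, and convexity gives $\phi(\ell)\ge1+\ell/20$.
This contradicts the upper bound on $\phi(\ell)$. Hence \eqref{eq:fast}
holds for all large $S$.
\end{proof}

\end{document}
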